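\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\numberwithin{equation}{section}

\def\O{\mathcal O}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\R{\mathcal R}
\def\Z{\mathcal Z}
\def\G{\mathcal G}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{K\"ahler-Einstein moduli of intersections of quadrics,\\ and hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the Gromov-Hausdorff compactification of the moduli space of K\"ahler-Einstein intersections of $k$ quadrics with a GIT quotient, for every $k$, provided the Fano index is at least $2k^2$. We also prove that, for every $d\geq 3$, all smooth hypersurfaces of degree $d$ and sufficiently large dimension are K-stable. Both results start from a first eigenvalue estimate for linear systems on singular K\"ahler-Einstein Fano varieties.
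\end{abstract}

\section{Introduction}

Gromov-Hausdorff (GH) limits of K\"ahler-Einstein (KE) Fano manifolds are K-polystable $\Q$-Fano varieties. Adding them to the moduli space of KE manifolds gives a compactification which agrees with the projective \emph{K-moduli space} of algebraic geometry \cite{DS, CDS, SSY, LWX, Xu}. This general theory does not say which varieties occur. Even for complete intersections it is not known in general what the limits are, or whether all the smooth members are KE.

After the two dimensional work of \cite{MM, OSS}, Spotti and Sun \cite{SS} proved that for intersections of \emph{two} quadrics the compactification is the classical GIT quotient. They also reduced the same statement for cubic hypersurfaces to a gap conjecture for the volumes of singularities. Cubics were settled in dimensions three and four in \cite{LX, Liu22}, and recently in all dimensions by Kong-Shen-Zhao-Zhao and by Pan-Wu (see the account in \cite{LiuXu}). A proof of the gap conjecture has been announced in \cite{OAI}.

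Our first result extends the main theorem of \cite{SS} to any number of quadrics. A complete intersection of $k$ quadrics in $\C\P^{n+k}$ has Fano index $n+1-k$.

\begin{thm}\label{MT1}
Let $k\geq 2$ and $n+1-k\geq 2k^2$. Then the GH compactification of the moduli space of KE intersections of $k$ quadrics in $\C\P^{n+k}$ is naturally identified with
$$Gr(k,\Sym^2\C^{n+k+1})/\!\!/SL(n+k+1,\C),$$
and this quotient is isomorphic to a connected component of the K-moduli space. A point of the Grassmannian is GIT semistable (resp.\ polystable) if and only if it cuts out an $n$-dimensional K-semistable (resp.\ K-polystable) $\Q$-Fano variety. In particular, every smooth such intersection is K-stable.
\end{thm}

The general Fano complete intersection, other than a linear space or a quadric, is K-stable \cite{CDG}. For $k\geq3$, K-stability of \emph{every} smooth intersection of $k$ quadrics was known, as far as we are aware, only in some cases of Fano index one (see the introduction of \cite{CDG}).

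For hypersurfaces of degree $d\geq 4$ the K-moduli space is in general different from the GIT quotient. The basic problem is then whether every smooth Fano hypersurface $X_d\subset \C\P^{n+1}$ is K-stable \cite[Problem 6]{XZ26}. This is known when the index $r=n+2-d$ is $1$ or $2$, or when $n\geq r^3$ \cite{Fu, AZ1, AZ2}. The recent preprint of K.~Liu and H.~Xu \cite{LiuXu} covers $d=4$, the range $n\leq 2d$, and $d=5$, $n\leq 11$. For each $d\geq5$ these results reach only finitely many dimensions. We prove the statement in all but finitely many.

\begin{thm}\label{MT2}
For every $d\geq 3$ there is an integer $n_0(d)$ such that every smooth hypersurface of degree $d$ and dimension $n\geq n_0(d)$ is K-stable, and hence admits a KE metric.
\end{thm}

We do not reach the whole Fano range in either theorem. The number $n_0(d)$ is effective but enormous. We return to this in Section \ref{further}.

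The method of \cite{SS} shows that the limit $L$ of the hyperplane class is a line bundle, and then applies a classification. As $n\to\infty$, even with the gap conjecture, it needs the volume to be more than $1/e$ times that of $\C\P^n$. The actual ratios tend to $(2/e)^k$ and $de^{1-d}$, which is too small for $k\geq4$ and for $d\geq4$. We bound instead the number of \emph{algebraic relations} among the sections of $L$ (Proposition \ref{rank}). For this we combine two known tools. One is the eigenvalue estimate of Bourguignon-Li-Yau \cite{BLY}, in the vector bundle form of Arezzo-Ghigi-Loi \cite{AGL}, who suggested using it as an obstruction to KE metrics. The other is the semistability theorem of Druel-Guenancia-P\u aun \cite{DGP}, which is also applied to the system $|L|$ in \cite{LiuXu}. Theorem \ref{MT1} follows quickly.

For Theorem \ref{MT2} we do not classify the limits. We use Proposition \ref{rank} to cut a degenerating family down to a linear section of bounded dimension, and there we compare two quantities. K-semistability of the limit then forces a certain invariant $\Delta$, which measures how far the family is from a family of hypersurfaces, to satisfy $n\Delta\leq C(d)\Delta$.

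\section{Limits of complete intersections}\label{prelim}

We collect here the known results that we need. Put $\O=\C[[t]]$ and $K=\C((t))$. By a base change we mean adjoining a root of $t$.

Let $X_K\subset\P^{N-1}_K$ be a smooth K-stable complete intersection of dimension $n\geq3$ and Fano index $r$, and write
$$\kappa=n+1-r .$$
By properness of K-moduli, after a base change $X_K$ is the generic fiber of a $\Q$-Gorenstein family $\Z\to\Spec\O$ with K-polystable special fiber $Z$. We call $Z$ a \emph{KE limit}. It carries a weak KE metric, which has bounded potentials and is smooth on $Z^{reg}$ \cite{SSY, LWX}. Let $\mathcal L$ be the closure of a hyperplane section of $X_K$, let $L=\mathcal L|_Z$, and put
$$\R=\bigoplus_{j\geq0}H^0(\Z,j\mathcal L),\qquad R=\bigoplus_{j\geq 0}H^0(Z,jL).$$
The next lemma is standard (compare \cite[Theorem 3.1]{Liu22}).

\begin{lem}\label{ring}
$L$ is an ample $\Q$-Cartier Weil divisor with $-K_Z\sim rL$. The ring $R$ is a normal Gorenstein domain and $\R/t\R=R$. In particular $R$ has the Hilbert function of $X_K$.
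\end{lem}

\begin{proof}
Since $Z$ is an integral principal divisor, $-K_{\Z}\sim r\mathcal L$. As $\Z$ is klt, the sheaves $\O(j\mathcal L)$ are Cohen-Macaulay \cite[Corollary 5.25]{KM}, so they restrict to $\O_Z(jL)$. Kawamata-Viehweg vanishing and Serre duality give $H^i(Z,jL)=0$ for $0<i<n$ and all $j$. Hence sections lift and $R$ is Cohen-Macaulay, with canonical module $R(-r)$.
\end{proof}

We normalize degrees by $\deg D=D\cdot L^{n-1}/L^n$, and use the following facts.

\begin{itemize}
\item[(F1)] \cite[Theorems A and B]{DGP} On a KE $\Q$-Fano variety, the tangent sheaf and its canonical extension by the structure sheaf are slope semistable. The slope of $T_Z$ is $r/n$. On $Z^{reg}$ the jet bundle $J^1L$ is the dual of the canonical extension tensored with $L$, so it is semistable of slope $\kappa/(n+1)$.

\item[(F2)] (Fujita, Li, Fujita-Odaka, Blum-Jonsson; see \cite{Xu}.) Every prime divisor $G$ over $Z$ has log discrepancy
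$$A_Z(G)\geq \frac{r}{L^n}\int_0^\infty\vol(L-sG)\,ds .$$
Moreover, let $\varepsilon>0$ and let $j$ be large and divisible. Then for every basis $s_1,\dots,s_q$ of $R_j$ the pair $\big(Z,(1-\varepsilon)\frac{r}{qj}\sum \operatorname{div}s_i\big)$ is log canonical.

\item[(F3)] The local volumes of $Z$ are at least $(\frac{n}{n+1})^n(-K_Z)^n$ \cite{Liu18}. The Cartier index of $L$ at a point is at most $n^n$ divided by the local volume \cite{XZ21}. So this index is at most $(\frac{n+1}{r})^n\leq e^{n\kappa/r}$.
\end{itemize}

\section{First eigenvalue and algebraic relations}

For a subspace $V\subset H^0(Z,L)$, let $h(V)$ be the transcendence degree of the algebra generated by $V$. It is the generic rank of the evaluation map $V\otimes\O_Z\to J^1L$.

\begin{prop}\label{rank}
Let $Z$ be an $n$-dimensional KE $\Q$-Fano variety and $L$ a Weil divisor with $-K_Z\sim rL$, where $\kappa=n+1-r>0$. Then every nonzero subspace $V\subset H^0(Z,L)$ satisfies
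$$\dim V-h(V)<\frac{\kappa}{r}\,\dim V.$$
\end{prop}

\begin{proof}
Passing to a subspace, we may assume that $V$ minimizes $h(V')/\dim V'$ among its nonzero subspaces $V'$. Put $v=\dim V$, $h=h(V)$ and $g=v-h$, and assume $g>0$. Let $\G\subset V\otimes\O$ be the kernel of the evaluation map. It is a subbundle of rank $g$ over some affine open set $U\subset Z^{reg}$. Let $\omega\in2\pi c_1(L)$ be the KE metric, so that $Ric\,\omega=r\omega$, and let $\mu$ be the probability measure proportional to $\omega^n$.

\emph{Step 1.} Every bounded smooth function $\phi$ on $U$, with mean value $\bar\phi$, satisfies
\begin{equation}\label{lich}
r\int|\phi-\bar\phi|^2d\mu\leq\int|\bar\partial\phi|^2d\mu .
\end{equation}
Indeed, view $\phi$ as an $(n,0)$-form with values in $K_U^{-1}$, whose curvature is $r\omega$. H\"ormander's estimate on the Stein manifold $U$ gives $\psi$ with $\bar\partial\psi=\bar\partial\phi$ and $r\int|\psi|^2d\mu\leq\int|\bar\partial\phi|^2d\mu$. The function $\phi-\psi$ is holomorphic and $L^2$. It therefore extends to $Z^{reg}$ and is constant, which proves \eqref{lich}.

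\emph{Step 2.} Fix a Hermitian metric $H$ on $V$. Let $\Pi(z)$ be the orthogonal projection onto $\G_z$, and let $\bar\Pi$ be its mean value. The curvature of $\det\G^\vee$ has trace $|\bar\partial\Pi|^2$ with respect to $\omega$. This curvature form is smooth on a resolution of the map $z\mapsto\G_z$, and $\omega$ has bounded potentials. Hence $\int|\bar\partial\Pi|^2d\mu=n\deg\G^\vee$. Now $\deg\G^\vee$ is the degree of the image of the evaluation map, which is at most $h\kappa/(n+1)$ by (F1). Applying \eqref{lich} to the entries of $\Pi$, we get
\begin{equation}\label{bly}
r\,(g-\tr\bar\Pi^2)\leq \frac{n}{n+1}\,h\kappa .
\end{equation}

\emph{Step 3.} We show that $H$ can be chosen with $\bar\Pi$ arbitrarily close to $\frac gv\,\mathrm{Id}$. On the symmetric space of metrics having the same determinant as a fixed $H_0$, consider
$$\Psi(H)=\int\log\frac{\det H|_{\G_z}}{\det H_0|_{\G_z}}\,d\mu(z).$$
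This function is geodesically convex, with gradient $\bar\Pi-\frac gv\mathrm{Id}$. Take a geodesic ray generated by a traceless endomorphism with eigenvalues $a_1<\dots<a_l$, and let $V_i$ be the sum of the first $i$ eigenspaces. The slope of $\Psi$ at infinity along this ray is
$$a_lg-\sum_{i<l}(a_{i+1}-a_i)\dim(\G_z\cap V_i),\qquad z \text{ general}.$$
By the choice of $V$ we have $\dim(\G_z\cap V_i)=\dim V_i-h(V_i)\leq\frac gv\dim V_i$. So the slope is nonnegative. Consequently $\Psi+\varepsilon\, \mathrm{dist}(H_0,\cdot)$ attains its minimum for every $\varepsilon>0$, and there $|\nabla\Psi|\leq\varepsilon$.

Letting $\varepsilon\to0$ in \eqref{bly} gives $rgh/v\leq\frac n{n+1}h\kappa$. Hence $g/v<\kappa/r$.
\end{proof}

\section{KE moduli of intersections of quadrics}

In this section $\kappa=k$, $N=n+k+1=r+2k$, and $r\geq2k^2$.

\subsection{The limits}

\begin{prop}\label{quadrics}
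Every KE limit $Z$ of intersections of $k$ quadrics is a complete intersection of $k$ quadrics in $\C\P^{n+k}$.
\end{prop}

\begin{proof}
By Lemma \ref{ring}, $\dim R_1=N$ and $\dim R_2=\dim\Sym^2R_1-k$. So there are $k$ linearly independent quadrics $q_1,\dots,q_k$ in the kernel of $\Sym^2R_1\to R_2$. Let $Y\subset\C^N$ be the scheme that they define.

Consider a nonzero combination of the $q_i$, of rank $\varrho$. It is an algebraic relation among $\varrho$ linearly independent sections of $L$. Proposition \ref{rank} gives $1<k\varrho/r$, hence $\varrho\geq2k+1$. It follows that the locus in $\C^N$ where $dq_1,\dots,dq_k$ are dependent has dimension at most
$$(k-1)+N-(2k+1)=N-k-2 .$$
Thus $Y$ is a complete intersection of dimension $n+1$ which is smooth in codimension one. It is a normal cone, so $\C[Y]$ is a domain.

Now apply Proposition \ref{rank} to $R_1$ itself:
$$N-h(R_1)<\frac{k(r+2k)}{r}\leq k+1 .$$
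So $h(R_1)\geq n+1$, and the homomorphism $\C[Y]\to R$ must be injective. The two rings have the same Hilbert function, so they are equal.
\end{proof}

\subsection{Moduli identification}

We now prove Theorem \ref{MT1}. Write $Gr=Gr(k,\Sym^2\C^N)$ and $G=SL(N,\C)$. Let $U\subset Gr$ be the open set of K-semistable $\Q$-Fano complete intersections. Its general point is K-stable \cite{AGP, CDG}.

For a member of $U$, the hyperplane bundle is the unique $r$-th root of the anticanonical bundle. This bundle and its section ring extend over any deformation, by the vanishing of intermediate cohomology. Hence $[U/PGL(N,\C)]$ is an open substack of the K-moduli stack. By Proposition \ref{quadrics} it contains every K-polystable point of its closure. Every point of the closure specializes to such a point, so the substack is also closed. We obtain a good quotient $\pi:U\to M$, where $M$ is a connected component of the K-moduli space. In particular $M$ is projective \cite{Xu}, and it has positive dimension by a dimension count.

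Let $A$ be an ample line bundle on $M$. Suppose that $Gr\setminus U$ contains a divisor. Then $\mathrm{Pic}(U)$ is finite, so a power of $\pi^*A$ is trivial. As $G$ has no characters, this power has a nowhere vanishing invariant section. That section descends to $M$, which is impossible. Thus $Gr\setminus U$ has codimension at least two, and $\pi^*A$ is a positive power of the Pl\"ucker bundle. Invariant sections extend from $U$ to $Gr$, and therefore $M=Gr/\!\!/G$.

For each such section $s$ the set $U\cap\{s\neq0\}$ is affine, because $\pi$ is an affine morphism. Its complement in the affine variety $\{s\neq0\}$ has codimension at least two, so it is empty. Hence $U=Gr^{ss}$. The closed orbits are the polystable points in both senses.

Smooth complete intersections form the complement of the discriminant divisor, and they have finite stabilizers \cite{Be}. So they are GIT stable, and hence K-stable. Finally, $M$ is homeomorphic to the GH compactification by \cite{LWX}. \qed

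\section{Hypersurfaces of large dimension}

Fix $d\geq3$, so that $N=n+2$, $r=N-d$ and $\kappa=d-1\geq 2$. We assume throughout that $n$ is large in terms of $d$. \emph{Bounded} means bounded in terms of $d$ alone.

Let $X$ be a smooth hypersurface of degree $d$. As the general hypersurface is K-stable, there is a form $f\in\O[X_1,\dots,X_N]$ defining a family $\mathcal X$ with special fiber $X$ and K-stable generic fiber. Let $\Z$, $Z$, $\R$ and $R$ be as in Section \ref{prelim}. Our goal is to prove that $Z\cong X$.

\subsection{A rigid linear section}

Put $\rho=n+1-h(R_1)$, so that the image of $Z$ under $|L|$ has dimension $n-\rho$. For large $n$, Proposition \ref{rank} gives $\rho<\kappa$. By (F3) there is a bounded $\ell$ such that $\ell L$ is Cartier.

\begin{lem}\label{base}
The dimension $b$ of the base locus of $|L|$ is bounded.
\end{lem}

\begin{proof}
We may assume $b\geq\rho$. At the generic point of a base component of codimension $n-b$, the log canonical threshold of $|L|$ is at most $n-b$ \cite[Theorem 18.22]{Ko}. So there is a resolution, on which $L\sim_\Q M+E$ with $M$ the free moving part, and a component $G$ of $E$ with multiplicity $e>0$, such that $A_Z(G)\leq(n-b)e$.

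Put $c_j=M^jL^{n-j}/L^n$. For $0\leq s\leq1$ we have $\vol(L-seG)\geq((1-s)L+sM)^n$. Integrating and using (F2),
$$\sum_{j=0}^nc_j\leq\frac{n+1}{r}(n-b)\leq n-b+2\kappa .$$
The difference $c_j-c_{j+1}=E\,M^jL^{n-j-1}/L^n$ is nonnegative, and it vanishes if $n-j-1>b$. Hence $c_j=1$ for $j<n-b$. Also $\ell^\rho M^{n-\rho}L^\rho$ is a positive integer, so $c_j\geq1/(d\ell^\rho)$ for $j\leq n-\rho$. Therefore $b-\rho+1\leq2\kappa d\ell^\rho$.
\end{proof}

A basis $x$ of $R_1$ defines a map $x:C=\Spec R\to\C^N$. For a linear subspace $P\subset\C^N$, let $R_P$ be the quotient of $R$ by the $N-\dim P$ linear forms that define $P$, and let $Z_P=\operatorname{Proj}R_P$. Put $m_1=\max(b,\rho)+4$, and let $P$ be general of dimension $m\geq m_1$. By Bertini's theorems, $Z_P$ is irreducible of dimension $m-2$ and smooth in codimension one. Since $R$ is Cohen-Macaulay, the linear forms are a regular sequence and $R_P$ is a normal domain.

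Call a derivation \emph{vertical} if it kills all linear forms. The following stabilization argument is in the spirit of the Mehta-Ramanathan restriction theorem.

\begin{lem}\label{rigid}
There is a bounded $m\geq m_1$ such that, for general $P$ of dimension $m$, the ring $R_P$ has no nonzero vertical derivation of negative degree.
\end{lem}

\begin{proof}
For $y\in C$ and $P\ni x(y)$, let $H(y,P)\subset\ker dx_y$ be spanned by the values at $y$ of the vertical derivations of $R_P$ of negative degree. Only finitely many degrees occur. So $\dim H(y,P)$ has a generic value $e(m)$, and $e(m)\leq\rho$. If $P\subset P'$, a vertical derivation of $R_{P'}$ descends to $R_P$, so $H(y,P')\subset H(y,P)$. Thus $e(m)$ is nonincreasing, and $e(m)=e(2m)$ for some $m=2^im_1$ with $0\leq i\leq\rho$. Suppose that $e=e(m)>0$.

Two general subspaces $P_1,P_2$ of dimension $m$ through a general point $x(y)$ lie in a general $P'$ of dimension $2m$. Then $H(y,P_1)=H(y,P')=H(y,P_2)$. So these spaces depend only on $y$, and they define a $\C^*$-invariant distribution on $C$. It does not contain the Euler field, since that field is not vertical. It therefore induces a saturated subsheaf $\mathcal H\subset T_Z$ of rank $e$.

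For general $P$, outside a subset of codimension two in $Z_P$, the variety $Z$ is smooth and $\mathcal H$ is a subbundle. There, a vertical derivation of degree $-a$ is a section of $\mathcal H\otimes L^{-a}$. Taking the wedge product of $e$ of them, we find that $\det\mathcal H-e'L$ is effective on $Z_P$ for some $e'\geq e$. Degrees can be computed on $Z_P$, because it is cut out by general members of $|L|$ and the base locus has codimension at least two in it. So $\mathcal H$ has slope at least $1$. This contradicts (F1), as $r/n<1$.
\end{proof}

Fix such an $m$ and such a $P$. Choose a basis $x=(x',x'')$ of $\R_1$, with $x'=(x_1,\dots,x_m)$, whose reduction satisfies $P=\{x''=0\}$. We do this by a general constant change of a given basis. Then the least order in $t$ of a coefficient of $f(x)$ is the same as for $f_P=f(x',0)$. The ring $\R$ is free over $\O[x'']$, and $\R_P=\R/(x'')$ has special fiber $R_P$ and generic fiber $K[x']/(f_P)$.

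\subsection{Degenerating the ambient space}

Write $\R_P=\O[y]/(\varphi)$, where the homogeneous generators $y$ begin with $x'$, and $\varphi$ is a list of homogeneous relations. Fix an $\O$-basis of $\R_P$ made of monomials in $y$. We use it to regard elements of $\R_P$ as polynomials in $y$. For $e\geq1$ consider the Jacobian map
$$J_e:\bigoplus_{i>m}(\R_P)_{\deg y_i-e}\longrightarrow\bigoplus_l(\R_P)_{\deg\varphi_l-e},\qquad \eta\mapsto\Big(\sum_i\eta_i\frac{\partial\varphi_l}{\partial y_i}\Big)_l .$$
By Lemma \ref{rigid} it is injective modulo $t$. So its image is a direct summand, and we fix a complement $Q_e$.

Let $\Lambda$ be $\O$, $K$ or $\C=\O/t$. By a \emph{deformation over $\Lambda$} we mean a graded algebra $\B$, free over $\Lambda[\tau]$ with $\deg\tau=e\geq1$, together with an identification $\B/\tau\B=\R_P\otimes\Lambda$ and given lifts of $x'$. For any homogeneous lifts $\tilde y$ of $y$ extending these, we can write uniquely
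$$\varphi(\tilde y)=\sum_{j\geq1}\tau^jp_j(\tilde y),$$
where the entries of $p_j$ lie in $\R_P\otimes\Lambda$. Adding $\tau^j\eta(\tilde y)$ to $\tilde y$ leaves $p_1,\dots,p_{j-1}$ unchanged and adds $J_{je}\eta$ to $p_j$. Hence there is a \emph{unique} choice of $\tilde y$ with $p_j\in Q_{je}\otimes\Lambda$ for all $j$. We call these $p_j$ the \emph{coefficients} of $\B$. By uniqueness they are compatible with change of $\Lambda$, and with substitutions $\tau=c\,\tau'^{\,i}$.

Apply this to $\B=K[x']$ with $\tau=f_P$. The coefficients are not all zero. Otherwise the $\tilde y$ would generate a proper subalgebra of $K[x']$ containing $x'$. After a base change there is thus an integer $u$ such that the $t^{ju}p_j$ are all integral, and not all divisible by $t$. Put
$$F=t^{-u}f,\qquad F_P=F(x',0),\qquad\A=\O[\tilde y,F_P]\subset K[x'] .$$
Since $\varphi(\tilde y)\in F_P\A$, induction on the degree shows that our monomials in $\tilde y$ form an $\O[F_P]$-basis of $\A$. So $\A$ is a deformation over $\O$ with parameter $F_P$, and \emph{some coefficient of $\A/t\A$ is nonzero}.

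The ring $\A/t\A$ is a Gorenstein domain, because $R_P$ is. Hence the $t$-adic order on $\A$ is a valuation $\nu$ of $K(x')$, and $\A=\{g\in K[x']:\nu(g)\geq0\}$. The linear forms in $\A$ are the $\O$-span of $x'$. We attach four nonnegative numbers to this situation:
\begin{itemize}
\item $a$ is the integer such that $t^{-a}dx_1\wedge\dots\wedge dx_m$ generates $\omega_{\A/\O}$;
\item $\sigma=\limsup_j m!\,\lambda_j/j^m$, where $\lambda_j$ is the length of $\A_j/\O[x']_j$;
\item $\Delta$ is the least integer such that $t^\Delta\partial_1,\dots,t^\Delta\partial_m$ preserve the valuation ring $\O_\nu$;
\item $\Theta$ is the largest order of pole in $t$ of a coefficient of $F_P$, or equivalently of $F$.
\end{itemize}
Differentiating $j$ times shows that $\A_j\subset t^{-j\Delta}\O[x']_j$. In particular
\begin{equation}\label{theta}
\Theta\leq d\Delta,\qquad\text{and}\qquad \A=\O[x']\ \text{ if }\ \Delta=0 .
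\end{equation}

The next lemma sharpens the K-semistability of projective space. It is an algebraic analogue of Aubin's improvement of the Moser-Trudinger inequality under a center of mass condition.

\begin{lem}\label{gain}
$a-\sigma\geq m^{-m}\Delta$.
\end{lem}

\begin{proof}
Put $\O_i=\O_\nu\cap K(x_i,\dots,x_m)$. Let $\delta_i\geq0$ be the least integer such that $t^{\delta_i}\partial_i$ preserves $\O_i$. We order the variables so that $\delta_1=\Delta$. Choose $g_i\in\O_i$ with $t^{\delta_i}\partial_ig_i$ a unit. The form $dg_1\wedge\dots\wedge dg_m=\prod\partial_ig_i\,dx'$ is regular on $\O_\nu$, so $\sum\delta_i\leq a$.

For $|\alpha|=j$, let $G_\alpha$ be the maximum of $\nu(g)$ over forms $g\in K[x']_j$ with lexicographic leading term $x^\alpha$ and leading coefficient $1$. Then $\lambda_j=\sum_{|\alpha|=j}G_\alpha$. Applying $\partial_1^{\alpha_1}$ to $g$, then $\partial_2^{\alpha_2}$, and so on, we get
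\begin{equation}\label{first}
G_\alpha\leq\sum\delta_i\alpha_i .
\end{equation}

We claim also that
\begin{equation}\label{second}
G_\alpha\leq(1-1/m)\,j\Delta .
\end{equation}
The $x_i$ are linearly independent in the domain $\A/t\A$. So $\Spec\A/t\A$ has $m$ smooth points whose images in $\C^m$ form a basis. They lift to $\O$-points $b_1,\dots,b_m$ of $\Spec\A$, which form a basis of $\O^m$. Every polynomial $g$ satisfies $\ord g(b_i)\geq\nu(g)$. Now use the $b_i$ as coordinate vectors. Given a monomial of degree $j$, with exponent $\beta$, pick $i$ with $\beta_i\geq j/m$. Up to a nonzero rational factor, its coefficient in $g$ is the value at $b_i$ of a derivative of $g$ of order $j-\beta_i$. So every coefficient of $g$ has order at least $\nu(g)-(1-1/m)j\Delta$. This conclusion is invariant under $GL(m,\O)$, and in the original coordinates one coefficient is $1$. This proves \eqref{second}.

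Together, \eqref{first} and \eqref{second} give
$$G_\alpha\leq\sum\delta_i\alpha_i-\Delta\max\{0,\alpha_1-(1-1/m)j\}.$$
Averaging over $\alpha$ and letting $j\to\infty$,
$$\sigma\leq\sum\delta_i-m\Delta\int_{1-1/m}^1(1-s)^{m-1}ds\leq a-m^{-m}\Delta .\qedhere$$
\end{proof}

The choice of $u$ is used in the following lemma. As in Brauer's method for diagonalizing forms \cite{Br}, we look at directions in which the mixed terms of $F$ are negligible.

\begin{lem}\label{cyclic}
Let $z\in\O^{N-m}$, and write
$$F(x',\tau z)=F_P+\sum_{0<j<d}\tau^jG_j(x')+\tau^dF(0,z).$$
If all the $G_j$ lie in $\O[x']$, then $F(0,z)\in\O$.
\end{lem}

\begin{proof}
Suppose not. After a base change, $F(0,z)$ has order $-d\gamma$ for an integer $\gamma>0$. Let $c\neq0$ be its leading coefficient. Consider the deformation $K[x',\tau]/(F(x',\tau z))$ over $K$. It has a model over $\O$, obtained from $\R$ by substituting $x''=\tau z$. So its coefficients are integral. With respect to the parameter $\tau'=t^{-\gamma}\tau$ they are therefore all divisible by $t$.

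With this parameter there is also the model $\B'=\A[\tau']/(F(x',t^\gamma\tau'z))$. Its equation is $F_P$ modulo $\tau'$, so $\B'$ is a deformation over $\O$. Modulo $t$ the equation is $F_P+c\tau'^d$. Hence $\B'/t\B'$ is obtained from $\A/t\A$ by substituting $F_P=-c\tau'^d$, and it has a nonzero coefficient. This contradicts the uniqueness of coefficients over $K$.
\end{proof}

\subsection{Using the smoothness of $X$}

By the theory of elementary divisors we can choose the coordinates $X_i$ so that $\R_1=\bigoplus\O\,t^{-w_i}X_i$. Put $W=\sum w_i$.

We need a consequence of Weyl's inequality, in the form used by Birch \cite{Bi}.

\begin{lem}\label{weyl}
Let $p$ be a form of degree $d$ on a complex vector space. Suppose that $p$ vanishes on the common zero set of $M$ forms $g_i$, of positive degrees less than $d$. Then $\{dp=0\}$ has codimension at most $2^{d-1}M$.
\end{lem}

\begin{proof}
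Let $c$ be this codimension. We may specialize to a finite field $\mathbb F_q$ of large characteristic, preserving the hypothesis and $c$. We then let $q$ grow through field extensions. Let $\chi$ be a nontrivial additive character, and let $\mathbb E$ denote an average. The proportion of points at which all the $g_i$ vanish is
$$\mathbb E_{\lambda\in\mathbb F_q^M}\,\mathbb E_z\,\chi\Big(p(z)+\sum\lambda_ig_i(z)\Big).$$
By the Lang-Weil estimate it is at least $\frac12q^{-M}$ for infinitely many $q$.

Let $B$ be the polarization of $p$. Differencing $d-1$ times removes the $g_i$. It bounds the $2^{d-1}$-th power of the modulus of each inner average by the proportion of tuples with $B(z_1,\dots,z_{d-1},\cdot)=0$. These tuples form a cone which meets the diagonal in $\{dp=0\}$. So this cone has codimension at least $c$, and the proportion is $O(q^{-c})$. Hence $c\leq2^{d-1}M$.
\end{proof}

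\begin{lem}\label{smooth}
$Nu-dW\leq(d-1)C_1\Theta$, where $C_1=2^{d-1}m^d+2m$.
\end{lem}

\begin{proof}
Let $T$ be the set of points $x\in\O^N$ at which all the $\partial F/\partial x_i$ are integral. This condition depends only on $x$ modulo $t^\Theta$. We estimate the codimension of $T$, in the sense of jets, from both sides.

On the complex vector space $(\O/t^\Theta)^{N-m}$, let $p(z)$ be the coefficient of $t^{-1}$ in $F(0,z)$. The hypothesis of Lemma \ref{cyclic} is the vanishing of at most $m^d\Theta$ forms in $z$, of degrees between $1$ and $d-1$. On their zero set $p$ vanishes, by that lemma. Moreover $dp(z)=0$ exactly when $\partial_iF(0,z)$ is integral for all $i>m$. Apply Lemma \ref{weyl}, and impose the $2m\Theta$ further homogeneous conditions that $x'\equiv0$ modulo $t^\Theta$ and that $\partial_iF$ be integral for $i\leq m$. We find that $T$ has codimension at most $C_1\Theta$.

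In the coordinates $X_i$ we have
$$T=\{\ord X_i\geq w_i,\ \ \ord\partial_if\geq e_i\ \text{ for all }i\},\qquad e_i=u-w_i .$$
Multiplying points by $t^c$ replaces $(w_i,u)$ by $(w_i+c,u+dc)$, and does not change $Nu-dW$. So we may assume $w_i\geq0$ and $e_1\geq\dots\geq e_N\geq0$. Then $T$ has codimension at most $W+C_1\Theta$ in $\{\ord X_i\geq0\text{ for all }i\}$.

Let $\bar f$ be the equation of $X$. Since $X$ is smooth, the $\partial_i\bar f$ form a regular sequence. So for general constant linear coordinates $Y_i$, and for every $j$, the forms $\partial_1\bar f,\dots,\partial_j\bar f,Y_{j+1},\dots,Y_N$ have no common nontrivial zero. Let $\Sigma$ be the linear space of points at which each $Y_i$ is a polynomial in $t$ of degree less than $e_i/(d-1)$.

Suppose that $\Sigma\cap T$ contains a nonzero point, of order $c$. Let $j$ be the number of indices with $e_i>(d-1)c$. The leading coefficient of this point is a zero of $Y_i$ for $i>j$, and a zero of $\partial_i\bar f$ for $i\leq j$. This is impossible, so $\Sigma\cap T=\{0\}$. Since $T$ is a cone,
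$$W+C_1\Theta\geq\dim\Sigma\geq\frac{Nu-W}{d-1}.\qedhere$$
\end{proof}

\subsection{Comparison of the two families}

We now use the K-semistability of $Z$, through the argument with basis type divisors of Blum and Xu \cite{BX}.

\begin{lem}\label{compare}
$(N-1)a-(N-d)\sigma\leq\frac{d-1}{d}(Nu-dW)$.
\end{lem}

\begin{proof}
Let $\R'=\O[X]/(f)$. Its relative dualizing module is generated by $\Omega'=dX/df$. Adjunction from $\A$ to $\R_P$, and from $\R$ to $\R_P$, shows that the relative dualizing module of $\R$ is generated by $\Omega=t^{-a}dx/dF$. Up to a unit,
$$\Omega=t^{-(a+W-u)}\Omega' .$$

Let $j$ be large and divisible, and put $q=\dim R_j$. Choose a basis $s_i$ of $\R_j$ such that the $t^{\beta_i}s_i$ form a basis of $\R'_j$, and put $I_j=\sum\beta_i$. Let $D=\frac r{qj}\sum\operatorname{div}s_i$ on $\Z$. The pluricanonical form $\prod_i(\Omega^{j/r}/s_i)$, together with $dt/t$, trivializes a multiple of $K_\Z+Z+D$. Taking its order along the divisor $X\subset\mathcal X$, we see that $X$ has log discrepancy
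$$\frac{rI_j}{qj}-(a+W-u)$$
with respect to $(\Z,Z+D)$. By (F2) and inversion of adjunction, $(\Z,Z+(1-\varepsilon)D)$ is log canonical. So this number is at least $-\frac{\varepsilon}{1-\varepsilon}A_{\Z,Z}(X)$. Therefore
\begin{equation}\label{cm}
a+W-u\leq r\,\limsup_j\frac{I_j}{qj}.
\end{equation}

It remains to compute $I_j$, the index of $\det\R'_j$ in $\det\R_j$. The exact sequence
$$0\to K[x]_{j-d}\xrightarrow{\ F\ }K[x]_j\to\R_j\otimes K\to0$$
and the lattices $\O[x]_{j-d}$, $\O[x]_j$ define a third lattice $E_j$ in the determinant line. Filter by powers of $(x'')$ and use $\R_P=\A/(F_P)$. This shows that the index of $E_j$ in $\det\R_j$ is the coefficient of $s^j$ in
$$\frac{1-s^d}{(1-s)^{N-m}}\sum_i\lambda_is^i .$$
This coefficient is at most $(d\sigma+o(1))j^{N-1}/(N-1)!$. The index of $\det\R'_j$ in $E_j$ is
$$W\binom{j+N-1}{N}-W\binom{j-d+N-1}{N}-u\binom{j-d+N-1}{N-1}=(dW-u+o(1))\frac{j^{N-1}}{(N-1)!}.$$
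As $q\sim d\,j^{N-2}/(N-2)!$, inequality \eqref{cm} becomes
$$a+W-u\leq\frac{N-d}{N-1}\Big(\sigma+W-\frac ud\Big),$$
and this rearranges to the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Lemmas \ref{gain}, \ref{compare} and \ref{smooth}, together with \eqref{theta}, give
$$(N-d)\,m^{-m}\Delta\ \leq\ \frac{d-1}{d}(Nu-dW)\ \leq\ (d-1)^2C_1\Delta .$$
The numbers $m$ and $C_1$ are bounded. So for $N$ large we must have $\Delta=0$, and then $Nu=dW$.

By \eqref{theta}, $\A=\O[x']$ and $\Theta=0$. Hence $\R$ is generated by $x$, and $\R=\O[x]/(F)$. Up to a unit, the discriminant of $F(x)$ is that of $f(X)$ multiplied by $t^{(d-1)^{N-1}(dW-Nu)}$. It is therefore a unit, and $Z$ is a smooth hypersurface of degree $d$.

Smooth hypersurfaces are GIT stable, and $\mathcal X$ and $\Z$ have projectively equivalent generic fibers. So $X\cong Z$, and $X$ is K-polystable. Its automorphism group is finite, so it is K-stable. It admits a KE metric by \cite{CDS}.
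\end{proof}

\section{Further KE moduli: questions}\label{further}

One expects every smooth Fano complete intersection to be KE, with no restriction on the dimension (see \cite{CDG, XZ26}). This remains open. In the proof of Theorem \ref{MT2} the requirement that $n$ be large cannot be removed by sharpening constants: the number of conditions in Lemma \ref{cyclic} already grows exponentially with $d$. For each $d\geq5$ there remain finitely many dimensions between the range of \cite{LiuXu} and $n_0(d)$.

In Theorem \ref{MT1} the hypothesis on the index comes from the error term $2k^2/r$ in the proof of Proposition \ref{quadrics}. It is not sharp for $k=2$, where the conclusion holds for all $n\geq2$ by \cite{SS}.

\begin{prob}
Does Theorem \ref{MT1} hold for $n\geq Ck$, with an absolute constant $C$?
\end{prob}

Proposition \ref{rank}, and the arguments for Lemmas \ref{base} and \ref{rigid}, apply to complete intersections of any fixed multidegree. What we lack there is a version of Lemmas \ref{cyclic} and \ref{smooth} for several equations.

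\begin{prob}
Is every smooth complete intersection of fixed multidegree and sufficiently large dimension KE?
\end{prob}

\end{document}
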